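# Formal 3-manifolds and series-parallel graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the rational homotopy types of formal, closed, orientable $3$-manifolds. They correspond bijectively to the cycle matroids of graphs with no $K_4$ minor, and each is represented by an explicit connected sum of graph manifolds. In particular, a formal closed $3$-manifold with non-zero Alexander polynomial is rationally $S^3$ or the product of a circle and a surface. We also determine which rational homotopy types of link complements are formal. The main tool is a deformation theorem for representations of the holonomy Lie algebra of a $1$-formal group.

## 1. Introduction

### 1.1. Formality and cohomology jump loci

Two spaces have the same *rational homotopy type* if their Sullivan algebras of polynomial forms are weakly equivalent. A space is *formal* if its Sullivan algebra is weakly equivalent to its rational cohomology ring. Its fundamental group $\pi$, if finitely generated, is then *$1$-formal*: the Malcev Lie algebra $\mathfrak m(\pi)$ is the completion of a quadratic Lie algebra.

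The rational cohomology ring of a closed, connected, oriented $3$-manifold $M$ is encoded by its triple cup product form $\mu_M\in\bigwedge^3H_1(M,\mathbb Q)$. Sullivan [Sul] showed that all integral alternating $3$-forms occur. We determine which forms occur for formal manifolds.

The principal known restriction comes from the Tangent Cone theorem of Dimca, Papadima and Suciu [DPS09]. If $\pi_1(X)$ is $1$-formal, then the resonance varieties
$$\mathcal R^1_k(X)=\{a\in H^1(X,\mathbb C)\mid \dim H^1(H^\bullet(X,\mathbb C),a\,\cdot)\ge k\}$$
are the tangent cones at the identity to the characteristic varieties, and their components are rationally defined linear subspaces. Suciu [Su22] deduced that $M$ is not formal if $b_1(M)$ is even and positive and the Alexander polynomial $\Delta_M$ is non-zero, extending the fibered case treated in [PS10].

Formality has also been decided for certain Seifert manifolds (see [Su22, §9]), for boundary manifolds of line arrangements [CS], and for various mapping tori [BFM, Am]. The $1$-formal closed $3$-manifold groups with quasi-Kähler Malcev completion were classified rationally in [DPS11]. For a survey, see [Su23].

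### 1.2. Closed 3-manifolds

Let $\Gamma$ be a finite graph, possibly with loops and multiple edges, and orient its edges. Let $C_\Gamma\subset C_0(\Gamma,\mathbb Q)$ be the span of the boundaries $c_e=\partial e$. Enlarge $C_\Gamma$ to a vector space $V_\Gamma$ by adding one basis vector for each loop and two basis vectors $u_e,v_e$ for each other edge. Set
$$\mu_\Gamma=\sum_{e\text{ not a loop}}c_e\wedge u_e\wedge v_e\in{\textstyle\bigwedge^3}V_\Gamma .$$
When $\Gamma$ has no $K_4$ minor, we construct in §7 a connected sum of graph manifolds $M_\Gamma$ with this cup product form.

**Theorem 1.1.** *For a closed, connected, orientable $3$-manifold $M$, the following are equivalent.*

1. *$M$ is formal.*
2. *$\pi_1(M)$ is $1$-formal.*
3. *$M$ has the rational homotopy type of $M_\Gamma$, for some graph $\Gamma$ with no $K_4$ minor.*

*Moreover, $M_\Gamma$ and $M_{\Gamma'}$ have the same rational homotopy type if and only if the cycle matroids of $\Gamma$ and $\Gamma'$ are isomorphic.*

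The equivalence of (1) and (2) is known; see [FM] and [Su22, §7.2].

The theorem leaves finitely many formal types for each value of $b_1$, although $3$-forms have continuous moduli once $b_1\ge9$. A loop gives $S^1\times S^2$, and $g$ parallel edges give $S^1\times\Sigma_g$. The first type that is not a connected sum of these comes from a triangle and has $b_1=8$.

**Corollary 1.2.** *If $M$ is formal and $\Delta_M\ne0$, then $M$ has the rational homotopy type of $S^3$ or of $S^1\times\Sigma_g$ for some $g\ge 0$. In particular, every formal $M$ that fibers over the circle is rationally a product $S^1\times\Sigma_g$.*

### 1.3. Links in the 3-sphere

To *adjoin a cable* to a link is to add a new component that is an essential simple closed curve on the boundary of a thin tubular neighborhood of an old component.

**Theorem 1.3.** *A link complement in $S^3$ is formal if and only if it has the rational homotopy type of the complement of a link obtained from an unlink by successively adjoining cables.*

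Earlier obstructions to the formality of link complements appear in [PS04] and [Su22, §10]. The latter settles the case of two components.

### 1.4. Outline of the proof

In §2 we apply discontinuous derivations of $\mathbb C((s))$ to representations of a $1$-formal group. This yields first-order deformations of every finite-dimensional representation of the holonomy Lie algebra, with prescribed motion of its characters. Comparing two algebraic structures through the exponential map is an idea found in [Si, DPS09, BW], and the use of derivations goes back to Ax [Ax].

In §3 we extract two identities for $\mu_M$. They force $\mu_M$ to be a sum of blocks (§4), each of which will turn out to be the form of some $S^1\times\Sigma_g$ (§5). Two-dimensional representations control the linear relations among the blocks (§6). We construct the manifolds in §7 and treat links in §8.

## 2. A deformation theorem for 1-formal groups

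### 2.1. Rational structures

Unless otherwise stated, vector spaces are complex. If $W$ has a rational structure, each $\mathbb Q$-linear map $\delta\colon\mathbb C\to\mathbb C$ acts on $W$ through rational coordinates. The smallest rational subspace containing $b\in W$ is
$$\langle b\rangle=\{\delta b\mid \delta\in\operatorname{End}_{\mathbb Q}(\mathbb C)\}.$$

A point of a subspace defined over a field $\Bbbk\subset\mathbb C$ is *generic over $\Bbbk$* if its coordinates in a $\Bbbk$-basis are algebraically independent over $\Bbbk$. The default field is $\mathbb Q$. If $a$ is generic in a rational subspace $H$, then $\delta a$ takes every value in $H$ as $\delta$ runs through the derivations of $\mathbb C$.

### 2.2. Flat elements

Let $M$ be a finite connected complex with fundamental group $\pi$. Put $V=H_1(M,\mathbb C)$ and $W=H^1(M,\mathbb C)=V^*$. The holonomy Lie algebra $\mathfrak h$ is the free Lie algebra on $V$ modulo the image of $H_2(M,\mathbb C)\to\bigwedge^2V$.

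For an associative algebra $B$, call $X\in W\otimes B$ *flat* if $X^2=0$ in $H^\bullet(M,\mathbb C)\otimes B$. Equivalently, $X\colon V\to B$ extends to a Lie algebra map on $\mathfrak h$.

Suppose $\pi$ is $1$-formal, and fix an isomorphism $\mathfrak m(\pi)\mathbin{\widehat\otimes}\mathbb C\cong\widehat{\mathfrak h}$ inducing the identity on $V$. For finite-dimensional $B$, it gives a bijection, natural in $B$,
$$\operatorname{Hom}(\pi,1+sB[[s]])\longleftrightarrow\{\text{flat elements of }W\otimes sB[[s]]\}.\tag{2.1}$$
If $B$ is commutative, the flat element $X$ corresponds to $g\mapsto\exp X(g)$.

**Theorem 2.1.** *Suppose $\pi$ is $1$-formal. Let $B$ be a finite-dimensional algebra, let $X\in W\otimes B$ be flat, and let $\delta\colon\mathbb C\to\mathbb C$ be $\mathbb Q$-linear. There is $Y\in W\otimes B$ with the following properties.*

1. *$XY+YX=0$.*
2. *For every homomorphism $f$ from $B$ to a finite-dimensional commutative local algebra $R$, we have $f(Y)=\delta a_f\otimes1$, where $a_f\in W$ is the residue of $f(X)$.*

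*Proof.* As $\alpha$ runs through a $\mathbb Q$-basis of $\mathbb C$, the series $e^{\alpha s}$ are algebraically independent over $\mathbb C(s)$. Hence there is a derivation $D$ of $\mathbb C((s))$ over $\mathbb C(s)$ such that
$$D(e^{\alpha s})=\delta(\alpha)e^{\alpha s}\quad\text{for all }\alpha\in\mathbb C.$$

Let $\rho$ correspond to $sX$ under (2.1). With $\varepsilon^2=0$, the map $\rho'=\rho+\varepsilon s^ND\rho$ is again a homomorphism. Since $\pi$ is finitely generated, $\rho'$ takes values in $1+sB[\varepsilon][[s]]$ for large $N$. It therefore corresponds to a flat element $sX+\varepsilon Y(s)$. Every coefficient of $Y(s)$ satisfies (1).

For $g\in\pi$, the series $f\rho(g)$ is $e^{sa_f(g)}$ times an element of $R[s]$. Thus
$$f\rho'(g)=f\rho(g)\exp\big(\varepsilon s^N(\delta a_f)(g)\big).$$
By naturality, $fY(s)=s^N\delta a_f$. Take $Y$ to be the coefficient of $s^N$. ∎

## 3. Two constraints on the cup product form

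For a rational form $\mu\in\bigwedge^3V$ and $p,q\in W=V^*$, write $pq=\mu(p,q,\cdot)\in V$. If $\mu=\mu_M$, this is the cup product under Poincaré duality. A product of subspaces means the span of the products. Set
$$K_a=\{p\in W\mid ap=0\},\qquad\text{so that } aW=K_a^\perp .$$

We consider two conditions on $\mu$.

**(J)** If $ab=0$, $be_0=0$, and $be_i=ae_{i-1}$ for $1\le i\le m$, then $\mu(a,e_m,\langle b\rangle)=0$.

**(Q)** If $tw$ and $tw'$ lie in $K_tK_t$, then $\mu(t,w,w')=0$.

The case $m=0$ of (J) says that $K_bK_b\subset\langle b\rangle^\perp$.

For the rest of this section, $M$ is a closed, oriented $3$-manifold with $1$-formal fundamental group.

### 3.1. Jordan chains

**Proposition 3.1.** *The form $\mu_M$ satisfies* (J).

*Proof.* Let $R=\mathbb C[z]/(z^{m+1})$ and $p=\sum z^ie_i$, so that $(b-za)p=0$. Apply Theorem 2.1 over the upper triangular $2\times2$ matrices with entries in $R$. We obtain
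$$X=\begin{pmatrix}b-za&p\\0&0\end{pmatrix},\qquad Y=\begin{pmatrix}\delta b&p'\\0&0\end{pmatrix},$$
with $(b-za)p'+(\delta b)p=0$. Multiplying by $a$ gives $\mu(a,\delta b,p)=0$. Now take the coefficient of $z^m$. ∎

### 3.2. A quartic obstruction

**Proposition 3.2.** *The form $\mu_M$ satisfies* (Q).

*Proof.* Write $tw=\sum_\alpha p_\alpha q_\alpha$ and $tw'=\sum_\beta p'_\beta q'_\beta$, with all factors in $K_t$, and fix indices $\alpha_0,\beta_0$.

Form the quiver whose vertices are $i\in\{1,2,3\}$, $k\in\{4,5,6\}$, and the indices $\alpha,\beta$, with all arrows
$$i\to\alpha,\qquad \alpha\to k,\qquad k\to\beta,\qquad \beta\to i.$$
Let $A$ be its path algebra, graded by length, and let $A_+$ be the ideal generated by the arrows. We denote a path by its list of vertices and compose from left to right.

Choose $s_1,\dots,s_6\in\mathbb C$ linearly independent over the field $\mathbb Q(t)$ generated by the coordinates of $t$. Put $\xi_i=\prod_{i'\ne i}(s_i-s_{i'})^{-1}$ and $\xi_k=\prod_{k'\ne k}(s_k-s_{k'})^{-1}$, each product being taken within its own triple. Then
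$$\sum_i\xi_i=\sum_i\xi_is_i=\sum_k\xi_k=\sum_k\xi_ks_k=0.\tag{3.1}$$

Define a trace $\tau\colon A\to\mathbb C$ by giving the value $(s_i-s_k)\xi_i\xi_k$ to each cyclic rotation of the closed path $[i\alpha k\beta i]$, and $0$ to all other paths. The set
$$\mathcal I=\{u\in A_+\mid \tau(uA_+)=0\}$$
is a graded two-sided ideal containing all paths of length at least $4$. Let $X=X_0+X_1+X_2$, where
$$X_0=\sum_{v=1}^6s_v\,t\,[v],\qquad X_2=\sum_{i,k}\frac{w'[k\beta_0i]-w[i\alpha_0k]}{s_i-s_k},$$
$$X_1=\sum p_\alpha[i\alpha]+\sum q_\alpha[\alpha k]+\sum p'_\beta[k\beta]+\sum q'_\beta[\beta i].$$

We claim that $X$ is flat over $B=A/\mathcal I$. The parts of $X^2$ of length $0$ and $1$ vanish. In length $2$,
$$X_0X_2+X_2X_0=-\sum_{i,k}\big(tw[i\alpha_0k]+tw'[k\beta_0i]\big).$$
Modulo $\mathcal I$, the path $[i\alpha k]$ is independent of $\alpha$ and $[k\beta i]$ is independent of $\beta$. So this expression cancels the corresponding terms of $X_1^2$. The remaining terms of $X_1^2$ are multiples of $\sum_k[\alpha k\beta]$ and $\sum_i[\beta i\alpha]$. The terms of $X^2$ of length $3$ are multiples of
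$$\sum_k\frac{[i\alpha_0k\beta]}{s_i-s_k},\quad \sum_k\frac{[\alpha k\beta_0i]}{s_i-s_k},\quad \sum_i\frac{[k\beta_0i\alpha]}{s_i-s_k},\quad \sum_i\frac{[\beta i\alpha_0k]}{s_i-s_k}.$$
All six sums lie in $\mathcal I$ by (3.1), which proves the claim.

Choose a $\mathbb Q(t)$-linear map $\delta$ with $\delta(s_1)=1$ and $\delta(s_v)=0$ for $v>1$. Theorem 2.1 gives an element $Y\in t[1]+W\otimes A_+$ with $XY+YX\in H^2\otimes\mathcal I$.

Put $Z=X_1+2X_2$. Applying the length derivation to $X^2$ shows that $XZ+ZX\in H^2\otimes\mathcal I$. Since $Z\in W\otimes A_+$, cyclic invariance gives
$$0=\tau\big(Z(XY+YX)\big)=\tau\big((ZX+XZ)Y\big)=4\,\tau\big(X_2^2\,t[1]\big).$$
The last expression equals
$$-4\,\mu(w,w',t)\,\xi_1\sum_k\frac{\xi_k}{s_1-s_k}=-4\,\mu(w,w',t)\,\frac{\xi_1}{\prod_k(s_1-s_k)}.$$
Hence $\mu(t,w,w')=0$. ∎

**Example 3.3.** Consider $x\wedge u_1\wedge v_1+y\wedge u_2\wedge v_2+x\wedge y\wedge z$. Its first resonance variety is the union of the rational hyperplanes $x=0$ and $y=0$. Yet (Q) fails for the dual basis vectors $t=z^*$, $w=x^*$, $w'=y^*$. So no $3$-manifold with this cohomology ring is formal. ◊

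## 4. Decomposition into blocks

This section and the next concern rational $3$-forms alone. For the projective geometry of the kernels $K_a$ of a general $3$-form, see [DFMR].

### 4.1. Commuting operators

For each $a\in W$, the form $\omega_a=\mu(a,\cdot,\cdot)$ is symplectic on $W/K_a$. If $bK_a=0$, there is a unique operator $T_b$ on $W/K_a$ such that
$$a\,T_bx=bx .$$
It is self-adjoint for $\omega_a$. Applying a derivation $\delta$ of $\mathbb C$ to the equation $ab=0$ gives
$$\delta b\equiv T_b(\delta a)\pmod{K_a}.\tag{4.1}$$

**Lemma 4.1.** *If* (J) *holds, the generalized kernel of $T_b$ is $\omega_a$-orthogonal to $\langle b\rangle$.*

*Proof.* Lift a Jordan chain of $T_b$ to $W$ and apply (J). ∎

**Lemma 4.2.** *Let $\mu$ be any rational $3$-form, and let $a\in W$ be generic. Then $K_aK_a=0$, and the operators $T_b$ for $b\in K_a$ commute.*

*Proof.* Let $b,b'\in K_a$. Given $x\in W$, choose a derivation with $\delta a=x$. Evaluating $xb+a\,\delta b=0$ on $b'$ gives $\mu(x,b,b')=0$, so $bb'=0$. Differentiating this identity and using (4.1) gives $a(T_bT_{b'}-T_{b'}T_b)x=0$. ∎

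### 4.2. The blocks

Fix a generic $a\in W$, put $K=K_a$, and let $\Bbbk$ be the algebraic closure of $\mathbb Q(a)$ in $\mathbb C$.

**Proposition 4.3.** *Suppose $\mu$ satisfies* (J). *There are rational subspaces $U_j\subset V$, rational forms $\mu_j\in\bigwedge^3U_j$, and distinct functionals $\lambda_j\in K^*$ defined over $\Bbbk$, with $\lambda_j(a)=1$, having the following properties. Put $I_j=U_j\cap a^\perp$ and $W_j=(\sum_{i\ne j}I_i)^\perp$.*

1. *$K^\perp=\bigoplus I_j$, and $b|_{U_j}=\lambda_j(b)\,a|_{U_j}$ for $b\in K$.*
2. *$W_j$ maps onto $U_j^*$, $aW_j=I_j$, and $W_jW_j=U_j$. For $p,q\in W_j$ and $b\in K$, we have $bp=\lambda_j(b)\,ap$ and $pq=\mu_j(p,q,\cdot)$.*
3. *$\mu=\sum\mu_j$. Each $U_j$ has odd dimension at least $3$, and the kernel of $\mu_j$ at a generic point is a line.*

*Proof.* By (4.1), the image of $\langle b\rangle$ in $W/K$ contains $\operatorname{im}T_b$, for every $b\in K$. By Lemma 4.1, the generalized kernel of $T_b$ therefore lies in $(\operatorname{im}T_b)^\perp=\ker T_b$. Since $T_{b-\kappa a}=T_b-\kappa$, every $T_b$ is semisimple.

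Let $W/K=\bigoplus E_j$ be the orthogonal decomposition into joint eigenspaces, with eigenvalues $\lambda_j$. Define $W_j$ to be the preimage of $E_j$, and set $I_j=aW_j$ and $U_j=W_jW_j$. Orthogonality gives $K^\perp=\bigoplus I_j$ and $W_j=(\sum_{i\ne j}I_i)^\perp$.

Choose $b\in\ker\lambda_j$ generic over $\Bbbk$. Then $K_b=W_j$, so $U_j\subset\langle b\rangle^\perp$ by (J). The space $\langle b\rangle$ contains $\ker\lambda_j$, and its image in $W/K$ contains every $E_i$ with $i\ne j$. Its codimension is thus at most $\dim E_j+1$.

On the other hand, $U_j$ properly contains $I_j$, because $\omega_a$ is non-zero on $E_j$. Hence $U_j=\langle b\rangle^\perp$ is rational of dimension $\dim E_j+1$, and $I_j=U_j\cap a^\perp$. Since $U_j$ annihilates $\ker\lambda_j$, we obtain (1). It also follows that $W_j$ maps onto $U_j^*$, and that $W_j$ consists of the vectors proportional to $a$ on each $U_i$ with $i\neq j$.

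Since $W_jW_j=U_j$, the restriction of $\mu$ to $W_j$ descends to a form $\mu_j$ on $U_j^*$. This proves (2). It also shows that $\mu-\sum\mu_j$ vanishes whenever two arguments lie in the same $W_j$.

Now take $p_i\in W_i$, $p_j\in W_j$, $p_l\in W_l$, with distinct indices. Every block vanishes on this triple, and we must show that $\mu$ does too. By orthogonality we may subtract multiples of $a$, so assume $p_j|_{U_i}=0$ and $p_l|_{U_j}=0$.

For sufficiently general $\kappa$, the point $a'=a+\kappa p_i$ is generic. An automorphism of $\mathbb C$ carries $a$ to $a'$ and preserves all the $U_m$. As $p_j$ is proportional to $a'$ on every $U_m$ with $m\ne j$, statement (2) at $a'$ gives $a'p_j\in U_j$. Thus $p_ip_j\in U_j$, and $\mu(p_i,p_j,p_l)=0$.

Finally, restriction to the spaces $W_j$ shows that the sum of the rational spaces $\bigwedge^3U_j$ is direct, so each $\mu_j$ is rational. Its contraction with $a$ has rank $\dim E_j=\dim U_j-1$. ∎

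## 5. Forms with a single block

If $\dim W=2g+1\ge 3$, the non-zero points with $\dim K_a>1$ are the zeros of the Pfaffian $\operatorname{Pf}(\mu)$, a polynomial of degree $g-1$; see [Su22, §5.3].

**Proposition 5.1.** *Suppose $\mu$ satisfies* (J) *and* (Q)*, $g\ge2$, and $\operatorname{Pf}(\mu)$ is a non-zero product of rational linear forms. If $c$ is one of these factors, then $\mu=c\wedge\omega$ for some $2$-form $\omega$.*

*Proof.* We begin with an observation. If $b\ne0$ and $\dim K_b>1$, the Pfaffian vanishes on all of $K_b$. Thus $K_b$ lies in one of the rational hyperplanes making up $\{\operatorname{Pf}(\mu)=0\}$.

Let $H=c^\perp$, and now take $a$ generic in $H$. Then $K_a\subset H$, and $\dim K_a\ge3$ by parity. Hence $c=aw$ for some $w$, which necessarily lies in $H$. The kernel of $\mu|_H$ at $a$ is
$$K'=\{p\in H\mid ap\in\mathbb Cc\}=K_a\oplus\mathbb Cw ,$$
and it has dimension at least $4$. By Lemma 4.2 applied to $\mu|_H$, there is an alternating form $\eta$ on $K'$ such that
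$$pq=\eta(p,q)\,c\qquad(p,q\in K').$$

*Step 1: $\eta$ is non-degenerate.* Suppose $b\ne0$ lies in its radical. Then $bK_a=0$, so $T_b$ is defined on $W/K_a$. Write $W/K_a=F_0\oplus F_1$ orthogonally, with $T_b$ nilpotent on $F_0$ and invertible on $F_1$.

By (4.1) and Lemma 4.1, $T_bF_0$ is orthogonal to the hyperplane $H/K_a$. So $T_b|_{F_0}$ has rank at most one. This is also the rank of the alternating form $\mu(b,\cdot,\cdot)$ on $F_0$, so $T_bF_0=0$.

Since $w\in F_0$, we have $F_1\subset H/K_a$. By (4.1), the image of $\langle b\rangle$ contains $T_bF_1=F_1$. Therefore $K_b+\langle b\rangle=W$. But $K_b$ lies in a rational hyperplane, which contains $b$ and hence $\langle b\rangle$. This is a contradiction.

From now on, $T_b$ for $b\in K'$ denotes the commuting operators on $H/K'$ attached to $\mu|_H$.

*Step 2: these operators are semisimple.* Let $E_\lambda$ be a generalized joint eigenspace. Take $b\in\ker\lambda$ such that $\eta(b,\cdot)$ is not a multiple of $\lambda$. Such vectors span $\ker\lambda$. Choose $a'\in K'$ with $\eta(b,a')=0$ and $\lambda(a')\ne0$.

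The operator $T_{a'}^{-1}T_b$ is nilpotent on $E_\lambda$. So every $e\in E_\lambda$ lifts to the last term of a sequence $e_0,\dots,e_m$ in $H$ with
$$be_0\in\mathbb Cc,\qquad be_i-a'e_{i-1}\in\mathbb Cc .$$
Because $bK'=\mathbb Cc$, we can successively alter $e_0,\dots,e_m$ by elements of $K'$ so that all these expressions vanish. Condition (J) now gives $\mu(a',e_m,\langle b\rangle)=0$.

By (4.1) for $\mu|_H$, the vector $T_{a'}e$ is orthogonal to $\operatorname{im}T_b$. Hence $T_b$ vanishes on $E_\lambda$. It follows that $T_p=\lambda(p)$ on $E_\lambda$ for every $p\in K'$.

*Step 3: $H=K'$.* Otherwise there is a joint eigenvalue $\lambda$. Choose $t\in K'$ with $\eta(t,\cdot)=\lambda$. Then $\lambda(t)=0$ and $ta=c$, so $K_t\subset H$.

Put $N=K_tK_t$. The $\eta$-orthogonal of $t$ lies in $K_t$, and it is not isotropic because $\dim K'\ge4$. Thus $ta=c\in N$. By (Q), $a$ annihilates $N\cap tW=N\cap K_t^\perp$. So there is $a''\in a+K_t$ that annihilates $N$.

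Consider
$$L=\{p\in H\mid tp\in\mathbb Cc\}=K_t+\mathbb Ca''.$$
We have $\mu(a'',L,L)=0$. By Step 2, $L/K'=\ker T_t$ is a sum of joint eigenspaces, including $E_\lambda$, so $\omega_a$ is non-degenerate on it. The equation $\mu(a'',a,L)=0$ therefore gives $a''\in K'$. The equation $\mu(a'',E_\lambda,E_\lambda)=0$ then gives $\lambda(a'')=0$. This contradicts $c=ta''=\lambda(a'')c$.

Thus $H=K'$ and $\mu|_H=0$, which is the assertion. ∎

## 6. Relations among the blocks

Let $\mu=\mu_M$, with $\pi_1(M)$ $1$-formal, and return to the notation of §4.2. The functionals $\lambda_j$ represent a simple matroid $\mathsf M$. For a flat $S$ of $\mathsf M$, put $K_S=\bigcap_{j\in S}\ker\lambda_j$. Let
$$\mathcal Q=\Big\{(q_j)\in\bigoplus U_j\ \Big|\ \sum q_j=0\Big\}.$$
By Proposition 4.3(1), evaluation at $a$ is an isomorphism
$$\mathcal Q\xrightarrow{\ \cong\ }\Big\{(\kappa_j)\ \Big|\ \sum\kappa_j\lambda_j=0\Big\},\qquad (q_j)\mapsto(q_j(a)).\tag{6.1}$$

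We use two standard facts from [Ox, §§6.6 and 12.2]. A matroid has no $U_{2,4}$ or $M(K_4)$ minor exactly when it is the cycle matroid of a graph with no $K_4$ minor. Such a matroid is binary, so its representation over $\mathbb Q$ is unique up to linear isomorphism and rescaling of the vectors.

### 6.1. Two-dimensional representations

For $x,y\in K$, put
$$\Lambda_j=\begin{pmatrix}0&\lambda_j(x)\\ \lambda_j(y)&0\end{pmatrix},\qquad \ell_j^2=\lambda_j(x)\lambda_j(y).$$

**Lemma 6.1.** *Suppose that for each $j$, either $\ell_j\ne0$ or $\Lambda_j=0$. For every $\mathbb Q$-linear $\delta$, there is a linear map $Y\colon V\to M_2(\mathbb C)$ that vanishes on $U_j$ when $\Lambda_j=0$, and otherwise satisfies*
$$Y(u)=\delta(\ell_ja)(u)\,\Lambda_j/\ell_j\qquad(u\in I_j),\tag{6.2}$$
$$\operatorname{tr}(\Lambda_jY(u))=2\ell_j\,\delta(\ell_ja)(u)\qquad(u\in U_j).\tag{6.3}$$

*Proof.* The element $X=\left(\begin{smallmatrix}0&x\\y&0\end{smallmatrix}\right)$ is flat. Enlarge it to a block matrix $\left(\begin{smallmatrix}X&P\\0&Z\end{smallmatrix}\right)$ with $Z$ diagonal, as follows. For each $j$, each $e$ in a basis of $W_j$, and each $v$ in an eigenbasis of $\Lambda_j$, give $P$ the column $e\otimes v$ and give $Z$ the entry $\ell a$, where $\ell$ is the eigenvalue of $v$. The enlarged matrix is flat by Proposition 4.3(2).

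Apply Theorem 2.1 over the algebra of block matrices of this shape. We obtain $Y$ with $XY+YX=0$ and, for each column, an element $p\in W\otimes\mathbb C^2$ with
$$Xp+p\,\ell a+Y(e\otimes v)+(e\otimes v)\,\delta(\ell a)=0 .$$
Multiply on the left by $e'\otimes v^*$, where $e'\in W_j$ and $v^*\Lambda_j=\ell v^*$. The first two terms cancel. Since the products $e'e$ span $U_j$, we get
$$v^*Y(u)v=\delta(\ell a)(u)\,v^*v\qquad(u\in U_j).\tag{6.4}$$
This proves (6.3) and the assertion for $\Lambda_j=0$.

Next, write $Y\equiv\sum e_{jr}\otimes Y_{jr}$ modulo $K\otimes M_2(\mathbb C)$, where the $e_{jr}$ lift a basis of $W_j/K$. Then
$$0=XY+YX=\sum ae_{jr}\otimes[\Lambda_j,Y_{jr}].$$
The vectors $ae_{jr}$ are independent, so $Y_{jr}$ commutes with $\Lambda_j$. For $u\in I_j$, the matrix $Y(u)$ is a combination of the $Y_{jr}$ with this $j$. It is therefore determined by (6.4), which gives (6.2). ∎

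Below we use the fact that square roots of elements in distinct square classes of a field of characteristic zero are linearly independent over that field.

**Proposition 6.2.** *$\mathsf M$ is the cycle matroid of a simple graph $\Gamma_0$ with no $K_4$ minor.*

*Proof.* Let $S$ be a flat with $d=\dim K_S>0$. Choose representatives $j_1,\dots,j_m$ of the parallel classes of $\mathsf M/S$, and take $(x,y)\in K_S^2$ generic over $\Bbbk$. The numbers $\ell_{j_1},\dots,\ell_{j_m}$ are linearly independent over $\Bbbk$, so a $\Bbbk$-linear map $\delta$ can take arbitrary values on them.

For such $\delta$, we have $\delta(\ell_ja)=\delta(\ell_j)a$. By Lemma 6.1, $Y$ vanishes on all the $I_j$, and on $U_j$ for $j\in S$. Its entries therefore lie in $K_S$. If $x',y'$ are its off-diagonal entries, (6.3) reads
$$\lambda_j(x)\lambda_j(y')+\lambda_j(y)\lambda_j(x')=2\ell_j\,\delta(\ell_j).$$

For $j=j_1,\dots,j_m$, the left-hand sides thus define a surjective linear map $K_S^2\to\mathbb C^m$. Its kernel contains $(x,-y)$, so $m\le2d-1$. This excludes $U_{2,4}$, which has four points in rank two, and $M(K_4)$, which has six points in rank three. ∎

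**Lemma 6.3.** *Let $S$ be a flat and $q\in\mathcal Q$. If $q_i(a)=0$ for all $i\notin S$, then $q_i=0$ for all $i\notin S$.*

*Proof.* Take $(x,z)\in K\times K_S$ generic over $\Bbbk$, and put $y=x+z$ and $F=\Bbbk(x,z)$. For $j\in S$, we may take $\ell_j=\lambda_j(x)\in F$. Then $\Lambda_j=\ell_j\sigma$, where $\sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The numbers $1$ and $\ell_i$ for $i\notin S$ are linearly independent over $F$.

Fix $h\notin S$ and $w\in W$. Choose $\delta$ that vanishes on $F$ and on $F\ell_i$ for $i\ne h$, and satisfies $\delta(\ell_ha)=w$. By (6.2) and (6.3),
$$0=\sum_j\operatorname{tr}(\sigma Y(q_j))=w(q_h)\,\lambda_h(x+y)/\ell_h .$$
As $w$ is arbitrary, $q_h=0$. ∎

### 6.2. The branches at a block

Fix an edge $j$ of $\Gamma_0$. For each component $\alpha$ of the graph obtained by deleting both ends of $j$, let $S_\alpha$ be the set of edges meeting $\alpha$. Put
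$$V_\alpha=\sum_{i\in S_\alpha}U_i,\qquad \nu_\alpha=\sum_{i\in S_\alpha}\mu_i,\qquad\text{so that }\ \mu=\mu_j+\sum_\alpha\nu_\alpha .$$
By Proposition 4.3(2), the products defined by $\nu_\alpha$ span $V_\alpha$. In other words, $\nu_\alpha$ has zero radical on $V_\alpha^*$. The same holds for $\mu_j$ on $U_j^*$.

**Lemma 6.4.** *Each $V_\alpha\cap U_j$ is spanned by one rational vector $x_\alpha$, possibly zero. Functionals on $U_j$ and on the $V_\alpha$ that agree on the vectors $x_\alpha$ have a common extension to $V$.*

*Proof.* Under (6.1), a cycle $\gamma$ of $\Gamma_0$ determines a relation $q^\gamma\in\mathcal Q$, up to scale. By Lemma 6.3, $q^\gamma$ is supported on edges with both ends on $\gamma$.

A cycle that lies in no set $S_\alpha\cup\{j\}$ is cut by the chord $j$ into two cycles that do. Hence $\mathcal Q$ is spanned by relations each supported on a single set $S_\alpha\cup\{j\}$. So functionals that agree on the intersections $V_\alpha\cap U_j$ extend to $V$.

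A cycle $\gamma\subset S_\alpha$ cannot contain both ends of $j$. If it did, then $\gamma$, $j$, and a shortest path in $\alpha$ between the two open arcs of $\gamma$ would form a subdivided $K_4$. Thus $q^\gamma_j=0$ for these cycles.

Any relation $q$ supported on $S_\alpha\cup\{j\}$ with $q_j(a)=0$ is a combination of such $q^\gamma$, so it has $q_j=0$. Therefore evaluation at $a$ is injective on the rational subspace $V_\alpha\cap U_j$. ∎

Choose $z_\alpha\in V_\alpha^*$ with $z_\alpha(x_\alpha)=1$, taking $z_\alpha=0$ if $x_\alpha=0$. Extend each $p\in U_j^*$, linearly in $p$, to an element $\hat p\in W$ that equals $p(x_\alpha)z_\alpha$ on $V_\alpha$. Then
$$\hat p\,\hat q=\mu_j(p,q,\cdot).\tag{6.5}$$

**Proposition 6.5.** *There is a rational vector $c_j\in U_j$ such that $\mu_j=c_j\wedge\omega_j$ for some $2$-form $\omega_j$, and every $x_\alpha$ lies in $\mathbb Cc_j$.*

*Proof.* By (6.5), $\mu_j$ inherits (J) and (Q) from $\mu$.

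Suppose first that $\dim U_j\ge5$. The rank of $\mu(b,\cdot,\cdot)$ drops along the hypersurface $\{b\in W\mid \operatorname{Pf}(\mu_j)(b)=0\}$. So each component of this hypersurface is a component of the proper subvariety $\mathcal R^1_{\dim K}(M)$. By the Tangent Cone theorem, it is a rational hyperplane. Proposition 5.1 now gives $\mu_j=c\wedge\omega$, with $c$ rational.

If $\dim U_j=3$, then $\mu_j$ has this form for every non-zero rational $c\in U_j$. In that case we take $c$ to be one of the $x_\alpha$, unless they all vanish. In both cases, $\omega$ is non-degenerate on $c^\perp\subset U_j^*$.

Suppose that some $x=x_\alpha$ is not in $\mathbb Cc$. Choose $t\in c^\perp$ with $\mu_j(t,\cdot,\cdot)=c\wedge x$. Then $t(x)=0$, so $\hat t$ vanishes on $V_\alpha$. Put $N=K_{\hat t}K_{\hat t}$.

Each functional on $V_\alpha$ that kills $x$ extends to an element of $W$ vanishing on $U_j$ and on the other branches. Such an element lies in $K_{\hat t}$. The span of the products of these elements contains $x$. Otherwise, some $z\in V_\alpha^*$ with $z(x)=1$ would annihilate all the products, and would thus lie in the radical of $\nu_\alpha$. So $x\in N$.

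If $\dim U_j=3$, the same argument gives $c\in N$. If $\dim U_j\ge5$, then $c\in N$ by (6.5), because the $\omega$-orthogonal of $t$ in $c^\perp$ is not isotropic.

Finally, choose $w,w'\in U_j^*$ with $\hat t\hat w=c$ and $\hat t\hat w'=x$. Then $\mu(\hat t,\hat w,\hat w')\ne0$, contradicting (Q). ∎

### 6.3. The normal form

**Theorem 6.6.** *If $\pi_1(M)$ is $1$-formal, then $\mu_M$ is isomorphic over $\mathbb Q$ to $\mu_\Gamma$, for some graph $\Gamma$ with no $K_4$ minor.*

*Proof.* Lemma 6.4 and Proposition 6.5, applied to every $j$, give $\mathcal Q\subset\bigoplus\mathbb Cc_j$. Write $\mu_j=c_j\wedge\sum_{r=1}^{g_j}u_{jr}\wedge v_{jr}$ in a rational basis of $U_j$. The vectors $u_{jr},v_{jr}$, taken over all $j$ and $r$, are then independent modulo the span of the $c_j$.

Since $c_j(a)\ne0$, (6.1) shows that the $c_j$ represent $\mathsf M$. By unique representability, we may rescale them to be the boundaries of the edges of $\Gamma_0$, absorbing the scalars in the $u_{jr}$. To obtain $\Gamma$, replace each edge $j$ by $g_j$ parallel edges and add $\dim V/\sum U_j$ loops. ∎

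## 7. Graph manifolds

We now realize the forms $\mu_\Gamma$ by formal manifolds. In this section, Lie algebras are defined over $\mathbb Q$.

### 7.1. Two normalizations

The next lemma is familiar from the theory of symplectic and special expansions [Ma, AT].

**Lemma 7.1.** *Let $\mathfrak f$ be the completed free Lie algebra on $x,y$.*

1. *Some automorphism of $\mathfrak f$ takes $\log(e^xe^ye^{-x}e^{-y})$ to $[x,y]$.*
2. *There are $f,g\in\exp\mathfrak f$ with $fe^xf^{-1}\,ge^yg^{-1}=e^{x+y}$.*

*Proof.* Correct the error one degree at a time. Its leading term has the form $[A,x]+[B,y]$. In (1), remove it by the substitution $x\mapsto x-B$, $y\mapsto y+A$. In (2), replace $f,g$ by $e^{-A}f,e^{-B}g$. ∎

We also use two properties of Malcev completion. It preserves pushouts, and an endomorphism of a finitely generated Malcev Lie algebra that induces the identity on the abelianization is an automorphism.

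### 7.2. Networks

A *network* is a directed graph with a source and a sink, built from single edges by series and parallel composition. To a network $N$ we attach an orientable $3$-manifold $X_N$ with torus boundary, together with a basis $(\mathsf c,\mathsf m)$ of the boundary group.

* For a single edge, $X_N$ is the product of a one-holed torus and a circle. Here $\mathsf c$ is the fiber and $\mathsf m$ is the boundary of the base.
* For a composition of $N_1$ and $N_2$, glue $X_{N_1}$ and $X_{N_2}$ to the product of a pair of pants and a circle. In the parallel case, the fiber is $\mathsf c=\mathsf c_1=\mathsf c_2$, and $\mathsf m=\mathsf m_1\mathsf m_2$. In the series case, the fiber is $\mathsf m=\mathsf m_1=\mathsf m_2$, and $\mathsf c=\mathsf c_1\mathsf c_2$.

Let $\mathfrak h_N$ be the Lie algebra generated by $V_N$, with relations
$$[c_e,u_e]=[c_e,v_e]=0,\qquad \sum_{e\text{ entering }p}[u_e,v_e]=\sum_{e\text{ leaving }p}[u_e,v_e],\tag{7.1}$$
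where $p$ runs through the vertices other than the source and the sink.

Let $c_N\in C_N$ be the sink minus the source, and let $m_N$ be the sum of the $[u_e,v_e]$ over the edges leaving the source. Both are non-zero in $\mathfrak h_N$. For $m_N$, this follows by evaluating the brackets $[u_e,v_e]$ on a unit flow from source to sink.

**Lemma 7.2.** *There is an isomorphism $\mathfrak m(\pi_1X_N)\cong\widehat{\mathfrak h}_N$ taking $\log\mathsf c$ to $c_N$ and $\log\mathsf m$ to $m_N$.*

*Proof.* For a single edge, use Lemma 7.1(1).

For a parallel composition, $\pi_1X_N$ is the free product of the two groups modulo $\mathsf c_1=\mathsf c_2$. By induction, its Malcev Lie algebra is $\widehat{\mathfrak h}_N$, with $\mathsf c=e^{c_N}$ and $\mathsf m=e^{m_{N_1}}e^{m_{N_2}}$.

Evaluate the elements $f,g$ of Lemma 7.1(2) at $(m_{N_1},m_{N_2})$. They commute with $c_N$. Conjugating $\mathfrak h_{N_1}$ by $f$ and $\mathfrak h_{N_2}$ by $g$ therefore defines an automorphism of $\widehat{\mathfrak h}_N$. It fixes $\mathsf c$ and takes $\mathsf m$ to $e^{m_N}$.

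For a series composition, exchange the roles of $\mathsf c$ and $\mathsf m$. ∎

### 7.3. The closed manifolds

Suppose $\Gamma$ is $2$-connected, with at least two edges and no $K_4$ minor. By Duffin's theorem [Du], deleting an edge $e$ leaves a network $N$ whose terminals are the ends of $e$. Define $M_\Gamma=X_N\cup X_e$, identifying $\mathsf c$ with $\mathsf c$ and $\mathsf m$ with $\mathsf m^{-1}$.

To a bridge assign $T^3$, and to a loop assign $S^1\times S^2$. For a general graph with no $K_4$ minor, take the connected sum over its $2$-connected components, bridges and loops. The empty sum is $S^3$.

**Proposition 7.3.** *The manifold $M_\Gamma$ is formal, and its cup product form is isomorphic to $\mu_\Gamma$.*

*Proof.* Connected sums preserve formality and correspond to direct sums of forms. So it suffices to treat $M=X_N\cup X_e$.

By Lemma 7.2, $\mathfrak m(\pi_1M)$ is the completion of the amalgam $\mathfrak h_\Gamma$ of $\mathfrak h_N$ and $\mathfrak h_e$ over the abelian subalgebra spanned by $c_N$ and $m_N$. This Lie algebra has the quadratic presentation (7.1), with $p$ now running through all vertices.

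Identify $H_1(M,\mathbb Q)$ with $V_\Gamma$. The contractions of $\mu_M$ with covectors make up the space of quadratic relations. Inspecting (7.1), we see that a $3$-form whose contractions lie in this space must have the form $\sum c'_e\wedge u_e\wedge v_e$, with $c'_e\in C_\Gamma$. Contracting with $u_e^*$ gives $c_e'=\kappa_ec_e$. Since the contractions of $\mu_M$ give all the relations, every $\kappa_e$ is non-zero. Thus $\mu_M\cong\mu_\Gamma$. This form has zero radical, so $H^\bullet(M,\mathbb Q)$ is generated in degree one.

We now use the Mayer–Vietoris sequence for amalgams of Lie algebras [KM]. Each $\mathfrak h_N$ is built from copies of $\mathbb Q\oplus\operatorname{Lie}(u,v)$ by amalgamating over lines, so $H_{\ge3}(\mathfrak h_N)=0$. Hence $\dim H_3(\mathfrak h_\Gamma)\le1$ and $H_{\ge4}(\mathfrak h_\Gamma)=0$.

The graded Chevalley–Eilenberg algebra of $\mathfrak h_\Gamma$ is a $1$-minimal model both for $M$ and for its cohomology ring. The two structure maps are injective on cohomology in degrees at most $2$. They are surjective in all degrees, since $H^\bullet(M,\mathbb Q)$ is generated in degree one. By the bounds above, both are quasi-isomorphisms. ∎

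### 7.4. Proofs of the main results

*Proof of Theorem 1.1.* Proposition 7.3 gives (3) ⇒ (1). If $M$ is formal, Theorem 6.6 shows that it has the same rational cohomology ring as some $M_\Gamma$. Both manifolds are formal, so (3) follows. The equivalence of (1) and (2) was recalled in §1.2.

By unique representability, the cycle matroid of $\Gamma$ determines $\mu_\Gamma$. Conversely, let $a$ be generic for $\mu_\Gamma$. Then $K_a$ consists of the vectors proportional to $a$ on each span of $c_e,u_e,v_e$. It maps onto $C_\Gamma^*$, and
$$\dim K_a=\dim C_\Gamma+\#\{\text{loops}\},\qquad \det T_b=\prod_{e\text{ not a loop}}\Big(\frac{b(c_e)}{a(c_e)}\Big)^2 .\tag{7.2}$$
The linear factors of this determinant, with their multiplicities, recover the matroid on the edges that are not loops. The first formula then recovers the number of loops. ∎

*Proof of Corollary 1.2.* If $b_1(M)=0$, then $\Gamma$ has no edges. Otherwise, $\Delta_M\ne0$ implies that the first characteristic variety is a proper subvariety near the identity [Su22, §6.3]. By the Tangent Cone theorem, $\dim K_a=1$ for generic $a$. By (7.2), the edges of $\Gamma$ form a single loop or a single parallel class. Fibered manifolds have non-zero Alexander polynomial, which gives the last assertion. ∎

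## 8. Links in the 3-sphere

### 8.1. The linking graph

Let $X$ be the complement of a link with linking numbers $\ell_{ij}$, and put $y_i=\sum_{j\ne i}\ell_{ij}x_j$. Identify $H^1(X,\mathbb C)$ with $\mathbb C^n$ using the meridians. Restriction to the boundary tori identifies $H^2(X,\mathbb C)$ with the vectors in $\mathbb C^n$ of sum zero, and
$$(ab)_i=a_i\,y_i(b)-b_i\,y_i(a).\tag{8.1}$$
Replacing $\ell_{ij}$ by $d_id_j\ell_{ij}$, with $d_i\in\mathbb Q^*$, gives an isomorphic ring.

The *linking graph* has an edge of weight $\ell_{ij}$ whenever $\ell_{ij}\neq0$. For a weighted graph $G$ with at least two vertices, define a sum over spanning trees,
$$P_G=\sum_T\ \prod_{ij\in T}\ell_{ij}\ \prod_i x_i^{\deg_T(i)-1}.$$
If $G$ has at least three vertices, then
$$P_G|_{x_i=0}=y_i\,P_{G-i}.\tag{8.2}$$
By induction, $P_G\ne0$ exactly when $G$ is connected.

Call a connected graph *linear* if it is a single vertex or if $P_G$ is a constant times a product of rational linear forms. By (8.2), connected induced subgraphs of linear graphs are linear.

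If all $a_i\ne0$, then $K_a$ consists of the coordinatewise products $\lambda a$, with $\lambda$ in the kernel of the Laplacian with weights $\ell_{ij}a_ia_j$. By the matrix-tree theorem, $\dim K_a$ exceeds its generic value exactly when $P_G(a)=0$ for some component $G$. The Tangent Cone theorem therefore gives the following.

**Lemma 8.1.** *If $X$ is formal, all components of its linking graph are linear.*

### 8.2. Linear graphs

Cherkashin, Petrov and Prozorov [CPP, CP] related the factorization and real stability of $P_G$ to distance-hereditary graphs. We need a variant of their results for weights of arbitrary signs, and give a direct proof.

**Lemma 8.2.** *A linear graph with at least two vertices has distinct vertices $i,j$ and a number $\kappa\in\mathbb Q$ such that $\ell_{ik}=\kappa\ell_{jk}$ for all $k\ne i,j$.*

*Proof.* The *cut rank* of a set $J$ of vertices is the rank of $(\ell_{ik})_{i\in J,\,k\notin J}$. We first show that a linear graph with $n\ge4$ vertices has a set $J$ of cut rank one with $2\le|J|\le n-2$.

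If some $x_i$ divides $P_G$, then $G-i$ is disconnected by (8.2), and a suitable union of its components works. Otherwise, let $H$ be a hyperplane in $\{P_G=0\}$ and take $a$ generic in $H$. Using the product (8.1) for $G$, choose $p=\lambda a\in K_a$ with $\lambda$ non-constant. The plane spanned by $a$ and $p$ lies in $\{x_1\cdots x_nP_G=0\}$, and hence in $H$.

For $x\in H$, choose a derivation with $\delta a=x$. Differentiating $ap=0$ gives $a\,\delta p=px$. Since $y_i(p)=\lambda_iy_i(a)$, we have $(px)_i=\lambda_i(ax)_i$. Thus the subspace $aH\subset\mathbb C^n$ is stable under multiplication by $\lambda$. It is then stable under multiplication by the indicator function of any union $J$ of level sets of $\lambda$.

All products have coordinate sum zero, so $\sum_{i\in J}(ax)_i=0$ for $x\in H$. Since $a$ is generic, the rational $2$-form
$$\sum_{i\in J,\ k\notin J}\ell_{ik}\,x_i\wedge x_k$$
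vanishes on the hyperplane $H$. It has rank at most two, so $J$ has cut rank one.

We can choose $J$ of the required size unless the level sets have sizes $1$ and $n-1$. In that case a coordinate vector lies in $K_a$, which contradicts connectedness.

To prove the lemma, we may assume $n\ge3$. Choose a minimal proper set $J$ of cut rank one with $|J|\ge2$. Suppose $|J|\ge3$, and take a vertex $k\notin J$ adjacent to $J$. The graph induced on $J\cup\{k\}$ is connected, hence linear. Apply the first part to it, and take the side $J'$ not containing $k$. Then $2\le|J'|<|J|$, and $J'$ has cut rank one in $G$, a contradiction. So $|J|=2$, as required. ∎

### 8.3. Proof of Theorem 1.3

We first show that a link obtained from an unlink by adjoining cables has formal complement. We prove by induction that the Malcev Lie algebra of its group $\pi$ is the completion of a quadratic Lie algebra $\mathfrak h$, with each peripheral subgroup conjugate into $\exp\mathfrak h_1$. This holds for an unlink.

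Adjoining a cable of slope $\mathsf c$ attaches the product of a pair of pants and a circle, with fiber $\mathsf c$. Let $(\mathsf c,\mathsf d)$ be a basis of the old peripheral subgroup. The new group is
$$\langle\pi,\mathsf x\mid[\mathsf c,\mathsf x]=1\rangle,$$
and its two new peripheral subgroups are generated by $\mathsf c,\mathsf x$ and by $\mathsf c,\mathsf d\mathsf x$.

After conjugation, $c=\log\mathsf c$ and $d=\log\mathsf d$ have degree one. Add to $\mathfrak h$ a generator $x$ and the relation $[c,x]=0$. Send $\mathsf x$ to $f^{-1}ge^xg^{-1}f$, where $f,g$ come from Lemma 7.1(2), evaluated at $(d,x)$. This gives an isomorphism of Malcev completions, under which $\mathsf d\mathsf x$ is conjugate to $e^{d+x}$. The induction is complete. A link complement is homotopy equivalent to a $2$-complex, so $1$-formality implies formality [Mc].

Conversely, suppose $X$ is formal. By Lemma 8.1, it suffices to realize every weighted graph with linear components by adjoining cables, up to a rescaling $\ell_{kl}\mapsto d_kd_l\ell_{kl}$. A graph with no edges is realized by an unlink.

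Otherwise, choose $i,j,\kappa$ as in Lemma 8.2, in a component that has an edge. By induction, the graph with $i$ deleted is realized, with scaling factors $d_k$. Choose $d_i\in\mathbb Q^*$ so that
$$(p,q)=d_i\,(\kappa/d_j,\ d_j\ell_{ij})$$
is a primitive integer vector. Adjoin to the $j$-th component the cable consisting of $p$ longitudes and $q$ meridians. Its linking number with the $k$-th component is $d_id_k\ell_{ik}$, for every $k\neq i$.

The resulting complement is formal and has the same rational cohomology ring as $X$. Hence the two spaces have the same rational homotopy type. ∎

The proof of Theorem 2.1 uses the grading of the holonomy Lie algebra, and our results do not settle the corresponding question for finite models.

**Problem 8.3.** Classify the rational homotopy types of closed $3$-manifolds and link complements that admit a $1$-finite $1$-model in the sense of [Su22]. Is each of them represented by a connected sum of graph manifolds?

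## References

[AT] A. Alekseev, C. Torossian, *The Kashiwara–Vergne conjecture and Drinfeld's associators*, Ann. of Math. 175 (2012).

[Am] J. Amorós, *Symplectized Torelli mapping tori*, arXiv:2401.07926.

[Ax] J. Ax, *On Schanuel's conjectures*, Ann. of Math. 93 (1971).

[BFM] G. Bazzoni, M. Fernández, V. Muñoz, *Non-formal co-symplectic manifolds*, Trans. Amer. Math. Soc. 367 (2015).

[BW] N. Budur, B. Wang, *Cohomology jump loci of quasi-compact Kähler manifolds*, Pure Appl. Math. Q. 16 (2020).

[CPP] D. Cherkashin, F. Petrov, P. Prozorov, *On stability of spanning tree degree enumerators*, arXiv:2209.04413.

[CP] D. Cherkashin, P. Prozorov, *On stability of weighted spanning tree degree enumerators*, arXiv:2310.18051.

[CS] D. Cohen, A. Suciu, *The boundary manifold of a complex line arrangement*, Geom. Topol. Monogr. 13 (2008).

[DFMR] P. De Poi, D. Faenzi, E. Mezzetti, K. Ranestad, *Fano congruences of index 3 and alternating 3-forms*, Ann. Inst. Fourier 67 (2017).

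[DPS09] A. Dimca, S. Papadima, A. Suciu, *Topology and geometry of cohomology jump loci*, Duke Math. J. 148 (2009).

[DPS11] A. Dimca, S. Papadima, A. Suciu, *Quasi-Kähler groups, 3-manifold groups, and formality*, Math. Z. 268 (2011).

[Du] R. J. Duffin, *Topology of series-parallel networks*, J. Math. Anal. Appl. 10 (1965).

[FM] M. Fernández, V. Muñoz, *Formality of Donaldson submanifolds*, Math. Z. 250 (2005).

[KM] D. Kochloukova, C. Martínez-Pérez, *Bass–Serre theory for Lie algebras: a homological approach*, J. Algebra 585 (2021).

[Mc] A. Măcinic, *Cohomology rings and formality properties of nilpotent groups*, J. Pure Appl. Algebra 214 (2010).

[Ma] G. Massuyeau, *Infinitesimal Morita homomorphisms and the tree-level of the LMO invariant*, Bull. Soc. Math. France 140 (2012).

[Ox] J. Oxley, *Matroid Theory*, 2nd ed., Oxford University Press, 2011.

[PS04] S. Papadima, A. Suciu, *Homotopy Lie algebras, lower central series and the Koszul property*, Geom. Topol. 8 (2004).

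[PS10] S. Papadima, A. Suciu, *Algebraic monodromy and obstructions to formality*, Forum Math. 22 (2010).

[Si] C. Simpson, *Subspaces of moduli spaces of rank one local systems*, Ann. Sci. École Norm. Sup. 26 (1993).

[Su22] A. Suciu, *Cohomology jump loci of 3-manifolds*, Manuscripta Math. 167 (2022).

[Su23] A. Suciu, *Formality and finiteness in rational homotopy theory*, EMS Surv. Math. Sci. 10 (2023).

[Sul] D. Sullivan, *On the intersection ring of compact three manifolds*, Topology 14 (1975).
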